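\documentclass[12pt,reqno]{amsart}

\usepackage{amsthm,amssymb,amsmath,amsfonts}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\AG}{\mathfrak{A}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\ka}{\Bbbk}
\newcommand{\kka}{\overline{\Bbbk}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Frac}{\operatorname{Frac}}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
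\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{notation}{Notation}

\title{Monodromy of unirational parametrizations of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ka$ be a finitely generated transcendental extension of $\Q$ and $N \geqslant 6$ be an even number. We construct a conic bundle surface $X$ over $\ka$ with a dominant rational map $\Pro^2_{\ka} \dashrightarrow X$ of degree $N$, such that the monodromy group of every dominant rational map $\Pro^2_{\ka} \dashrightarrow X$, of any degree, has the alternating group $\AG_N$ as a subquotient. Thus there are unirational surfaces none of whose parametrizations is solvable by radicals, and every finite group is unavoidable in the parametrizations of some unirational surface.
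\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\ka$ of characteristic zero. A \textit{parametrization} of a surface $X$ over $\ka$ is a dominant rational map $f: \Pro^2_{\ka} \dashrightarrow X$, and $X$ is \textit{$\ka$-unirational} if it has one. The \textit{monodromy group} $\Mon(f)$ is the Galois group of the normal closure of $\ka(\Pro^2)$ over $\ka(X)$. It is solvable exactly when the parameters can be expressed by radicals in the coordinates on~$X$. If $\ka$ is algebraically closed, Castelnuovo's theorem allows one to choose $f$ birational. Over other fields the next simplest parametrizations are quotient maps, and these are known to be rare. A typical result is the following.

\begin{theorem}[{\cite[Theorem 1.2]{TrCubic}}]
\label{cubic}
Let $S$ be a smooth cubic surface with a $\ka$-point and $G$ be a nontrivial group of its automorphisms. If $S / G$ is not $\ka$-rational, then $G$ has order $3$ and fixes no curve pointwise.
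\end{theorem}

Quotients of the other rational surfaces are described in \cite{TrConic} and \cite{TrDP}. As explained in \cite{TrConic}, this is the accessible case of a much harder problem. It is unknown whether every geometrically rational surface with a $\ka$-point is $\ka$-unirational, and there is no analogue of the equivariant minimal model program for parametrizations that are not Galois. Conic bundles with a $\ka$-point are $\ka$-unirational if they have at most seven degenerate fibres \cite{KM17}, if $\ka$ is henselian \cite{Yan85}, or if $\ka = \R$, where degree $2$ suffices \cite{Isk67}. The restrictions on general parametrizations known to us concern the degree. It annihilates certain cohomology groups \cite[Chapter IV]{Man74}, and degree $2$ can sometimes be excluded (see \cite{HTT}, and \cite{DJR} for multisections of threefold conic bundles).

We find a restriction that applies to all parametrizations at once. Say that a finite group \textit{involves} a group $H$ if $H$ is a quotient of one of its subgroups. Our main result is an Abel--Ruffini theorem for unirationality.

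\begin{theorem}
\label{main}
Suppose that $\ka$ has a discrete valuation whose residue field is Hilbertian of characteristic zero. Let $N \geqslant 6$ be even. Then there is a conic bundle $X \rightarrow \Pro^1_{\ka}$ such that

(i) $X$ has a parametrization of degree $N$ with monodromy group $\SG_N$;

(ii) the monodromy group of every parametrization of $X$ involves $\AG_N$.
\end{theorem}

The assumption holds for all finitely generated transcendental extensions of $\Q$, for function fields of complex varieties of dimension at least $2$, and for $\Q((s))$. The surface $X$ is given by an explicit equation (Example \ref{example}). Every finite group embeds in $\AG_N$ for large~$N$, so we obtain the following.

\begin{corollary}
\label{cor}
Let $\ka$ be as in Theorem \ref{main}. There is a $\ka$-unirational surface no parametrization of which is solvable by radicals. Moreover, for every finite group $H$ there is a $\ka$-unirational surface such that the monodromy group of each of its parametrizations involves $H$.
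\end{corollary}

We deduce Theorem \ref{main} from a structure theorem that holds over any field of characteristic zero. Denote by $d(X)$ the number of degenerate geometric fibres on a relatively minimal model of a conic bundle $X$, and by $X_\varphi$ its base change along a map $\varphi$.

\begin{theorem}
\label{structure}
For every $N \geqslant 5$ there is a constant $c(N)$ with the following property. Suppose that a conic bundle $X \rightarrow \Pro^1_{\ka}$ has a parametrization $f$ such that $\Mon(f)$ does not involve $\AG_N$. Then there is a finite morphism $\varphi: \Pro^1_{\ka} \rightarrow \Pro^1_{\ka}$ such that $\Mon(\varphi)$ is a quotient of $\Mon(f)$ and $d(X_\varphi) \leqslant c(N)$.
\end{theorem}

Note that we do not obtain a surface that is not unirational: our method gives no control over covers with large alternating monodromy. We also do not know whether Theorem~\ref{main} holds over number fields.

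To prove Theorem \ref{structure} we factor $f$ into primitive covers and show that none of them can turn the conics into curves of positive genus $g$ while $d$ is large. The Hodge bundle of a genus $g$ fibration on a rational surface has degree $g$. We bound this degree from below by a constant times $gd$. The main point is that the constant does not depend on the degree of the cover. It is obtained from the Hodge index theorem with coefficients in the tensor square of the permutation representation. The use of fixed points to restrict monodromy goes back to Zariski \cite{Zar26} and to Guralnick and Thompson \cite{GT90}. Our examples have many degenerate fibres that collide modulo the valuation and are permuted by a large group. A degeneration with nonsolvable Galois action was used for a different purpose by P\'al \cite{Pal04}.

The paper is organized as follows. Section $2$ contains preliminaries on conic bundles, permutation groups and families of covers. In Section $3$ we prove the lower bound for the Hodge class. In Section $4$ we apply it to covers of conic bundles and prove Theorem~\ref{structure}. In Section $5$ we construct the examples and prove Theorem \ref{main}.

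\begin{notation}
We write $\kka$ for an algebraic closure of $\ka$, and $\SG_n$ and $\AG_n$ for the symmetric and alternating groups. The number $N \geqslant 5$ is fixed throughout. A \textit{cover} is a dominant generically finite rational map. Its monodromy group is defined as above and acts on the sheets. A cover of degree greater than $1$ is \textit{primitive} if this action is primitive, that is, if the field extension has no proper intermediate fields. Every cover is a composition of primitive covers and birational maps, and the monodromy group of the composition involves those of the factors.
\end{notation}

\section{Preliminaries}

\subsection{Rational surfaces}

Let $X \rightarrow \Pro^1_{\ka}$ be a conic bundle and $\alpha \in \Br \ka(t)$ be the class of its generic fibre. Then $d(X)$ is the sum of the degrees of the closed points at which $\alpha$ is ramified. On a relatively minimal model the fibre over such a point is a pair of conjugate lines.

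\begin{theorem}[{\cite[Chapter 4]{Isk96}}]
\label{ratcrit}
If a conic bundle $X$ is $\ka$-rational then $d(X) \leqslant 3$.
\end{theorem}

The next lemma is standard (see \cite[Chapter III]{BHPV}).

\begin{lemma}
\label{budget}
Let $\pi: Y \rightarrow \Pro^1_{\kka}$ be a relatively minimal fibration of genus $g \geqslant 1$ on a rational surface, with geometric generic fibre $F$. For $v \in \Pro^1(\kka)$ let $T_v$ be the local monodromy and put $e_v = \chi_{\mathrm{top}}(\pi^{-1}(v)) - (2 - 2g)$. Then
$$
\deg \pi_* \omega_{Y / \Pro^1} = g, \qquad \sum_v e_v \leqslant 12g, \qquad e_v \geqslant 2g - \dim H^1(F)^{T_v}.
$$
\end{lemma}

\begin{proof}
The degree equals $\chi(\mathcal{O}_Y) + g - 1 = g$. Noether's formula gives $K_{Y / \Pro^1}^2 + \sum e_v = 12g$, and $K_{Y / \Pro^1}^2 \geqslant 0$. Finally, $H^1(\pi^{-1}(v))$ embeds in $H^1(F)^{T_v}$.
\end{proof}

\subsection{Groups}

For a permutation $\sigma$ of $\delta$ points, $\supp \sigma$ is the set of moved points and $\fix(\sigma)$ is the proportion of fixed points. We put
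$$
h(\sigma) = 1 - \frac{1}{\delta} \sum \frac{1}{e},
$$
where $e$ runs over the lengths of all cycles of $\sigma$, including fixed points. Then
\begin{equation}
\label{hbound}
\tfrac{3}{4} \left( 1 - \fix(\sigma) \right) \leqslant h(\sigma) \leqslant 1.
\end{equation}

\begin{lemma}
\label{subadd}
For permutations $\sigma_1, \ldots, \sigma_m$ put $\theta = \frac{1}{\delta} \left( \sum |\supp \sigma_i| - |\bigcup \supp \sigma_i| \right)$. Then
$$
\sum h(\sigma_i) - h(\sigma_1 \cdots \sigma_m) \geqslant \frac{\theta^2}{4m}.
$$
\end{lemma}

\begin{proof}
One has $\delta h(\sigma) = \sum (e - 1/e)$. Consider an orbit of $\langle \sigma_1, \ldots, \sigma_m \rangle$ of size $l \geqslant 2$. Suppose that the $\sigma_i$ have altogether $r$ nontrivial cycles on it, of lengths $e_1, \ldots, e_r$, and put $o = \sum e_j - l$. Transitivity gives $\sum (e_j - 1) \geqslant l - 1$, that is $r \leqslant o + 1$. The contribution of the orbit to $\delta$ times the left hand side is at least $o - \sum 1/e_j + 1/l$. This is zero if $o = 0$. Otherwise it is at least $(o - 1)/2 + 1/l \geqslant o^2 / (4ml)$, because $o \leqslant ml$. Now sum over the orbits and apply the Cauchy--Schwarz inequality.
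\end{proof}

\begin{lemma}
\label{mindeg}
Let $G$ be a primitive group not involving $\AG_N$. Then $\fix(\sigma) \leqslant 1 - 2^{-N}$ for every nontrivial $\sigma \in G$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2]{LS91} either $\fix(\sigma) \leqslant 2/3$ for all $\sigma \ne 1$, or $\AG_m^r \subset G \subset \SG_m \wr \SG_r$ acts on $\Lambda^r$, where $\Lambda$ is the set of subsets of a given size in $\{1, \ldots, m\}$. In the latter case $m < N$, and $\sigma$ moves a proportion at least $1 / |\Lambda| \geqslant 2^{-N}$ of the points.
\end{proof}

\begin{lemma}
\label{locfin}
Let $G$ be a primitive group not involving $\AG_N$, and let $\sigma_1, \ldots, \sigma_m \in G$ satisfy $\fix(\sigma_i) \geqslant \eta > 0$. Then the order of $\Gamma = \langle \sigma_1, \ldots, \sigma_m \rangle$ is bounded in terms of $N$, $m$ and~$\eta$.
\end{lemma}

\begin{proof}
In this proof ``bounded'' refers to $N$, $m$ and $\eta$. The socle $T$ of $G$ is transitive. Hence the mean, over $x \in T$, of the proportion of common fixed points of $\sigma_i$ and $x^{-1} \sigma_i x$ is at least~$\eta^2$. Therefore
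\begin{equation}
\label{comm}
\fix([\sigma_i, x]) \geqslant \eta^2 / 2 \quad \text{for a proportion at least } \eta^2 / 2 \text{ of all } x \in T.
\end{equation}

\textit{Step 1.} Suppose that $\fix(z) < \eta^2 / 2$ for all nontrivial $z \in T$. By \eqref{comm} the centralizer $T_0$ of $\Gamma$ in $T$ has bounded index. If $T$ is abelian then $G$ acts on $T$ by affine maps. The group $U = \sum [\sigma_i, T]$ is bounded, and $\gamma \in \Gamma$ is determined by the map $T / T_0 \rightarrow U$, $x \mapsto \gamma(x) - x$. If $T$ is not abelian then $T = T_1 \times T_2$, where $T_1$ is the normal core of $T_0$ in $T$ and $T_2$ is bounded. The centralizer of $T$ in $G$ is trivial, so $\Gamma$ embeds in $\operatorname{Aut}(T_2)$. In both cases $\Gamma$ is bounded.

\textit{Step 2.} By Step 1 we may assume that $T$ is not regular. By the O'Nan--Scott theorem \cite{LPS88}, $G \subset H \wr \SG_r$ acts on a product $\Lambda^r$, where $r \geqslant 1$ and $H$ is a primitive group on $\Lambda$ of almost simple or simple diagonal type, involved in $G$. The number $\fix(\sigma_i)$ is a product over the cycles of $\sigma_i$ on the set of coordinates. A cycle of length $l > 1$ gives a factor at most $|\Lambda|^{1 - l}$. A cycle of length $1$ with a nontrivial action on $\Lambda$ gives a factor at most $1 - 2^{-N}$. So $\Gamma$ changes only a bounded number of coordinates. If $\Lambda$ is bounded we are done. Otherwise $\Gamma$ does not permute the coordinates, and each component of $\sigma_i$ fixes a proportion at least $\eta$ of $\Lambda$. Thus we may assume that $G = H$ and that its degree is large.

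\textit{Step 3.} In the diagonal case $T = S^l$ with $S$ simple, and a nontrivial element of $T$ fixes either no points or a proportion $(|C_S(z)| / |S|)^{l - 1}$, where $1 \ne z \in S$. This tends to zero as the degree grows, so Step 1 applies.

In the almost simple case $T$ is of Lie type over some field $\mathbb{F}_q$. For a nontrivial irreducible character $\chi$ of $T$ and $1 \ne z \in T$ one has $|\chi(z)| / \chi(1) = O(q^{-1/2})$ by \cite{Gl95}. So Step 1 applies unless $q$ is bounded. Then $T$ is a classical group of large dimension, and $G / T$ is bounded.

Let $\rk(z)$ be the codimension of the largest eigenspace of a lift of $z \in T$ on the natural module. This function is subadditive and invariant under automorphisms of $T$. A bounded number of elements with bounded $\rk$ generate a bounded group. By \cite[Theorem 1.2.1]{LST11},
\begin{equation}
\label{LST}
|\chi(z)| / \chi(1) \leqslant q^{-\sqrt{\rk(z)} / 481}.
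\end{equation}
By \eqref{comm} and \eqref{LST} there are sets $A_i \subset T$ of density at least $\eta^2 / 2$ on which $\rk([\sigma_i, x])$ is bounded. Intersecting suitable translates of these sets, we see that $A = \bigcap A_i^{-1} A_i$ has density at least $(\eta^2 / 2)^m$. All the functions $\rk([\sigma_i, x])$ are bounded on $A$.

The group $\Gamma \cap T$ has bounded index in $\Gamma$, so it is generated by a bounded number of words $z$ of bounded length in the $\sigma_i$. For such $z$ the function $\rk([z, x])$ is bounded on $A$. Let $\rho = \sum m_\chi \chi$ be the permutation character of $T$ on the lines of the natural module. Then
$$
\frac{1}{|T|} \sum_{x \in T} \frac{\rho([z, x])}{\rho(1)} = \sum_\chi \frac{m_\chi \chi(1)}{\rho(1)} \cdot \frac{|\chi(z)|^2}{\chi(1)^2}
$$
is bounded away from zero. The multiplicity of the trivial character is bounded, while $\rho(1)$ is large. By \eqref{LST} the number $\rk(z)$ is bounded. Hence $\Gamma$ is bounded.
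\end{proof}

\begin{remark}
A solvable primitive group is affine. For such groups Lemma \ref{mindeg} is obvious and Lemma \ref{locfin} needs only Step 1. So the assertion about radicals in Corollary \ref{cor} does not depend on the classification of finite simple groups.
\end{remark}

\subsection{Covers of conics}
\label{covers}

Let $K = \ka(t)$, let $C$ be a smooth conic over $K$, and let $F \rightarrow C$ be a cover of degree $\delta$ by a smooth geometrically irreducible curve of genus $g \geqslant 2$. Let $Z \rightarrow C$ be its Galois closure and $G$ be its monodromy group. The curve $Z$ need not be geometrically connected. Denote the branch points by $b_1, \ldots, b_n \in C(\overline{K})$. Put $h_i = h(\sigma_i)$, where $\sigma_i$ generates an inertia group over $b_i$.

After a finite base change $B \rightarrow \Pro^1_{\kka}$ the cover $Z \rightarrow C$ extends to an admissible $G$-cover $\mathcal{Z} \rightarrow \mathcal{C}$ of a family of stable $n$-pointed curves of genus $0$, and all points over the $b_i$ become disjoint sections (see \cite{ACV03}). Let $\mathcal{F}$ be the quotient of $\mathcal{Z}$ corresponding to $F$. We introduce the following numbers, each divided by the degree of $B \rightarrow \Pro^1_{\kka}$:

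\begin{itemize}
\item $\lambda$ is the degree of the Hodge bundle of $\mathcal{F}$;
\item $\psi_i$ is minus the selfintersection of the section $b_i$ of $\mathcal{C}$;
\item $\ell_\eps$ is the thickness of a node $\eps$ of a fibre of $\mathcal{C}$.
\end{itemize}

We call the nodes $\eps$ \textit{edges}. An edge divides the branch points into two \textit{sides}, each with at least two elements. For any distinct $i$, $j$, $j'$ one has the well-known relation on $\overline{M}_{0,n}$
\begin{equation}
\label{keel}
\psi_i = \sum \ell_\eps \quad \text{over the edges separating } b_i \text{ from both } b_j \text{ and } b_{j'}.
\end{equation}
Choose a side $I_\eps$ of each edge. Averaging \eqref{keel} over $j$ and $j'$ gives
$$
\Psi := \sum_i \psi_i = \sum_\eps w_\eps \ell_\eps, \qquad w_\eps = \frac{|I_\eps| (n - |I_\eps|)}{n - 1}.
$$

Choose also a connected component $\Theta_\eps$ of the preimage in $\mathcal{Z}$ of the part of the fibre lying on the side $I_\eps$. On a nearby smooth fibre this part corresponds to a disc. So the stabilizer $G_\eps$ of $\Theta_\eps$ is generated by elements $\sigma_{\eps, i}$, $i \in I_\eps$, where $\sigma_{\eps, i}$ generates the stabilizer of a point of $\Theta_\eps$ over $b_i$. They can be chosen so that their product, in any prescribed order, is the monodromy $\sigma_\eps$ around the node.

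The following formula is known in various forms (cf. \cite{CH88}, \cite{KKZ11}).

\begin{lemma}
\label{hodgeclass}
One has $12 \lambda / \delta = \sum_i h_i \psi_i - \sum_\eps h(\sigma_\eps) \ell_\eps$.
\end{lemma}

\begin{proof}
Mark all points of $\mathcal{F}$ over the $b_i$ and apply Mumford's relation $12 \lambda = \kappa - \psi + \Delta$ to $\mathcal{F}$ and to $\mathcal{C}$. Here $\kappa$ is the square of the relative log canonical class and $\Delta$ is the total thickness of nodes. We have $\kappa_{\mathcal{F}} = \delta \kappa_{\mathcal{C}} = \delta (\sum \psi_i - \sum \ell_\eps)$. A cycle of $\sigma_i$ of length $e$ contributes $\psi_i / e$ to $\psi_{\mathcal{F}}$. A cycle of $\sigma_\eps$ of length $e$ contributes $\ell_\eps / e$ to $\Delta_{\mathcal{F}}$.
\end{proof}

Give the permutation representation $\R^\delta$ the scalar product in which the constant function $1$ has norm $1$. For $\sigma \in G$ let $y(\sigma)$ be the indicator function of $\supp \sigma$ minus its mean. Let $W \subset \R^\delta \otimes \R^\delta$ be the orthogonal complement of the $G$-invariants, and let $\nu(\sigma)$ be the projection of $y(\sigma) \otimes y(\sigma)$ to $W$. Then $\|\nu(\sigma)\| \leqslant 1$, the vector $\nu(\sigma)$ depends only on $\langle \sigma \rangle$, and $\nu(\gamma \sigma \gamma^{-1}) = \gamma \nu(\sigma)$.

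\begin{lemma}
\label{index}
Let $J$ be a $\Gal(\overline{K} / K)$-invariant set of branch points. Let $z_\eps$ be the orthogonal projection of $\sum_{i \in I_\eps \cap J} \nu(\sigma_{\eps, i})$ to $W^{G_\eps}$. Then
$$
\sum_\eps \|z_\eps\|^2 \ell_\eps \leqslant \sum_{i \in J} \|\nu(\sigma_i)\|^2 \psi_i.
$$
\end{lemma}

\begin{proof}
In this proof we do not divide by the degree of $B$. Consider the divisor
$$
D = \sum_P |G_P| \, \nu(G_P) \cdot P
$$
on $\mathcal{Z}$ with coefficients in $W$, where $P$ runs over the sections above $J$ and $G_P$ is the stabilizer of $P$. It is Galois invariant, so it has the same degree on all geometric components of $Z$. It is $G$-equivariant, so this degree lies in $W^G = 0$.

Let $\Phi_\eps$ be the vertical divisor $\sum_{\gamma \in G / G_\eps} \ell_\eps (\gamma z_\eps) \cdot \gamma \Theta_\eps$, and put $\Phi = \sum \Phi_\eps$. If $\sigma_\eps$ has order $e$, then over $\eps$ there are $|G| / e$ nodes of thickness $\ell_\eps / e$. At each of them the coefficient of $\Phi$ jumps by a vector of norm $\ell_\eps \|z_\eps\|$. Also $P^2 = -\psi_i / |G_P|$ for $P$ above $b_i$. Therefore
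$$
D^2 = -|G| \sum_{i \in J} \|\nu(\sigma_i)\|^2 \psi_i, \qquad D \cdot \Phi = -\Phi^2 = |G| \sum_\eps \|z_\eps\|^2 \ell_\eps.
$$
The Hodge index theorem, applied to each coordinate on each connected component of~$\mathcal{Z}$, gives $(D + \Phi)^2 \leqslant 0$.
\end{proof}

\section{Hodge class of a primitive cover}

In this section we prove the following estimate. We keep the notation of Subsection~\ref{covers}.

\begin{proposition}
\label{slope}
There are constants $c_0 > 0$ and $\delta_0$, depending only on $N$, with the following property. If $C(K) = \varnothing$, the group $G$ is primitive and does not involve $\AG_N$, and $\delta \geqslant \delta_0$, then $12 \lambda \geqslant c_0 \delta \Psi$.
\end{proposition}

Assume the contrary. Since $\lambda \geqslant 0$, there is a sequence of such covers with
\begin{equation}
\label{contrary}
\delta \rightarrow \infty, \qquad \Psi > 0, \qquad \lambda / (\delta \Psi) \rightarrow 0.
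\end{equation}
We omit the index of the sequence. Fix a nonprincipal ultrafilter; limits and the words ``almost all'' refer to it. Let $\GG$ be the ultraproduct of the groups $G$. For its elements we define $\fix$, $h$ and scalar products of the vectors $\nu$ as limits. Then
$$
1 - h(\sigma) = \sum_{e \geqslant 1} p_e(\sigma) / e^2,
$$
where $p_e(\sigma)$ is the limit proportion of points in cycles of length $e$. Let $\NN \subset \GG$ be the normal subgroup generated by the elements with $\fix > 0$. By Lemma \ref{locfin} it is locally finite.

\begin{lemma}
\label{disjoint}
Let $\sigma_1, \ldots, \sigma_m \in \GG$ be nontrivial and $m \geqslant 2$. Then $h(\sigma_1 \cdots \sigma_m) \leqslant \sum h(\sigma_i)$. If equality holds, then each $\sigma_i$ fixes each $\nu(\sigma_j)$, and $\langle \nu(\sigma_i), \nu(\sigma_j) \rangle > 0$ for $i \ne j$.
\end{lemma}

\begin{proof}
By Lemma \ref{subadd} the inequality holds, and equality gives $|\supp \sigma_i \cap \supp \sigma_j| / \delta \rightarrow 0$ for $i \ne j$. The commutator $[\sigma_i, \sigma_j]$ moves at most $3 |\supp \sigma_i \cap \supp \sigma_j|$ points, so it is trivial by Lemma \ref{mindeg}. Hence $\sigma_i$ fixes $\nu(\sigma_j)$. Moreover,
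$$
\langle y(\sigma_i), y(\sigma_j) \rangle = -(1 - \fix(\sigma_i))(1 - \fix(\sigma_j)) \ne 0.
$$
It remains to show that the $G$-invariant part of $y(\sigma_i) \otimes y(\sigma_i)$ tends to zero.

Let $r$ be the least dimension of a nontrivial irreducible constituent of $\mathbb{C}^\delta$. The invariant part is a positive semidefinite $G$-equivariant operator of trace at most $1$ that kills the constants. Its eigenvalues are at most $1 / r$, and so is its squared norm.

Suppose that $r$ is bounded. Nontrivial normal subgroups of $G$ are transitive, so every nontrivial constituent is faithful. By Jordan's theorem $G$ has a nontrivial abelian normal subgroup. Thus $G$ is an affine group of degree $p^l$ with $l \leqslant r$. Then $p \rightarrow \infty$, and $\fix(\sigma_1) \leqslant \lim 1 / p = 0$. This is impossible, since $\fix(\sigma_1) \geqslant 1 - \fix(\sigma_2) > 0$.
\end{proof}

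\begin{lemma}
\label{onelarge}
Let $a \in \GG$ have order $e \in \{2, 3, \ldots, \infty\}$ modulo $\NN$, and let $\sigma_1, \ldots, \sigma_m \in \NN$ be nontrivial, $m \geqslant 1$. If $e = \infty$ then $h(a) = 1$. In all cases
$$
h(a \sigma_1 \cdots \sigma_m) \leqslant h(a) + \frac{1}{e} \sum h(\sigma_i).
$$
If $e = 2$ and equality holds, then the projection $z$ of $\sum \nu(\sigma_i)$ to the invariants of $\langle a, \sigma_1, \ldots, \sigma_m \rangle$ satisfies $\|z\|^2 > \frac{1}{2} \sum \|\nu(\sigma_i)\|^2$.
\end{lemma}

\begin{proof}
If $a^l \notin \NN$ then $\fix(a^l) = 0$, so $p_l(a) = 0$. This settles the case $e = \infty$. For finite $e$ it gives $1 - h(a) = (1 - h(a^e)) / e^2$, and the same holds for $a' = a \sigma_1 \cdots \sigma_m$. The element $(a')^e$ is the product of $a^e$ and the elements $a^{-l} \sigma_i a^l$, where $0 \leqslant l < e$. The inequality now follows from Lemma \ref{disjoint}.

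Suppose that $e = 2$ and equality holds. Put $z_0 = \sum \nu(\sigma_i)$. By Lemma \ref{disjoint} the elements $a^2$ and $\sigma_i$ fix both $z_0$ and $a^{-1} z_0$. Moreover, $\|z_0\|^2 \geqslant \sum \|\nu(\sigma_i)\|^2$ and $\langle z_0, a^{-1} z_0 \rangle > 0$. Hence $z = \frac{1}{2} (z_0 + a^{-1} z_0)$ has the required norm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slope}]
For each $i$ we choose below a random pair $\{b_j, b_{j'}\}$ of other branch points, called the \textit{roots} of $b_i$. Let $\beta_{i \eps}$ be the probability that $\eps$ separates $b_i$ from both its roots. By \eqref{keel} one has $\psi_i = \sum_\eps \beta_{i \eps} \ell_\eps$. We also choose a set $J$ as in Lemma \ref{index}, and put
$$
u_\eps = \frac{1}{w_\eps} \Bigl( \sum_i \beta_{i \eps} h_i - h(\sigma_\eps) \Bigr), \qquad
v_\eps = \min \Bigl\{ 1, \frac{1}{w_\eps} \Bigl( \|z_\eps\|^2 - \sum_{i \in J} \beta_{i \eps} \|\nu(\sigma_i)\|^2 \Bigr) \Bigr\}.
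$$
These numbers are bounded in all cases below. By Lemmas \ref{hodgeclass} and \ref{index}, for any $\eta > 0$ one has
\begin{equation}
\label{combined}
12 \lambda / \delta \geqslant \sum_\eps (u_\eps + \eta v_\eps) w_\eps \ell_\eps.
\end{equation}

Call a sequence of edges, one for almost every cover, \textit{good} if either $\lim u_\eps > 0$, or $\lim u_\eps = 0$ and $\lim v_\eps > 0$. Suppose that in each cover a class of edges is given, and that all sequences taken from these classes are good. The set of all limits of $(u_\eps, v_\eps)$ over such sequences is compact. Hence there are $\eta, c > 0$ such that $u_\eps + \eta v_\eps \geqslant c$ on the whole class, for almost all covers. If the classes consist of all edges, then \eqref{combined} contradicts \eqref{contrary}.

\smallskip
\textit{Case 1: $n \rightarrow \infty$.} Let $J$ be the set of all branch points. Choose the roots uniformly, so that $\sum_i \beta_{i \eps} = w_\eps$, and let $I_\eps$ be the smaller side. If $|I_\eps| \rightarrow \infty$, then $\lim u_\eps \geqslant \frac{3}{4} 2^{-N}$ by \eqref{hbound} and Lemma \ref{mindeg}.

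Suppose that $|I_\eps|$ is bounded. Then $\beta_{i \eps} \rightarrow 1$ for $i \in I_\eps$, and the sum of the remaining $\beta_{i \eps}$ tends to zero. Apply Lemma \ref{disjoint} to the elements $\sigma_{\eps, i}$. We get $\lim u_\eps \geqslant 0$. In the case of equality $z_\eps = \sum \nu(\sigma_{\eps, i})$ and the cross terms of $\|z_\eps\|^2$ are positive, so $\lim v_\eps > 0$. Thus all sequences are good, a contradiction.

\smallskip
From now on $n$ is constant, and so is the partition of the branch points into Galois orbits. Call $b_i$ \textit{small} if $\sigma_i \in \NN$, and \textit{large} otherwise. This depends only on the conjugacy class of the inertia group, since elements of $\NN$ have finite order. So the set of small points is Galois invariant, and we take it for $J$. The number $L$ of large points is even, because $C$ has no divisors of odd degree. A large point has $h_i \geqslant 3/4$ in the limit, by \eqref{hbound}.

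We can choose the $\sigma_i$ so that their product is $1$ and they generate a transitive group. The corresponding subgroup of $\GG$ is finitely generated and infinite. Since $\NN$ is locally finite, its image in $\GG / \NN$ is infinite. Hence $L \geqslant 2$, and if $L = 2$ then both large elements have infinite order modulo $\NN$.

\smallskip
\textit{Case 2: $L \geqslant 4$.} Choose the roots of $b_i$ uniformly among the pairs of large points different from $b_i$. Let $I_\eps$ be a side containing $l \leqslant L / 2$ large points. We check that all sequences are good.

If $l = 0$ then $\beta_{i \eps}$ is $1$ for $i \in I_\eps$ and $0$ otherwise, and we argue as in Case 1.

If $l = 1$ then $\beta_{i \eps}$ is $1$ for the large point of $I_\eps$, is $1 - 2/L \geqslant 1/2$ for the small points of $I_\eps$, and is $0$ otherwise. By Lemma \ref{onelarge} one has $\lim u_\eps \geqslant 0$. Equality is possible only if $L = 4$ and $e = 2$, and then the same lemma gives $\lim v_\eps > 0$.

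If $l \geqslant 2$ then the large points contribute at least
$$
\frac{3}{4} \cdot \frac{l (L - l)}{L - 1} \geqslant 1
$$
to $\lim \sum \beta_{i \eps} h_i$, and every small point contributes a positive amount. So $\lim u_\eps > 0$ unless $n = L = 4$ and $h(\sigma_i) = 3/4$ for all $i$. In the latter case $p_2(\sigma_i) = 1$, so the $\sigma_i$ are involutions by Lemma \ref{mindeg}. Then $g \leqslant 1$ by the Hurwitz formula, which is excluded.

\smallskip
\textit{Case 3: $L = 2$.} Let $b_1$ and $b_2$ be large. By Lemma \ref{onelarge} one has $h_1, h_2 \rightarrow 1$. Take the roots $\{b_2, b_3\}$ for $b_1$, the roots $\{b_1, b_3\}$ for $b_2$, and the roots $\{b_1, b_2\}$ for all small points. Let $\ell'$ be the sum of $\ell_\eps$ over the edges separating $b_1$ from $b_2$, and $\ell''$ be the sum over the other edges.

An edge of the second kind has a side consisting of small points, so sequences of such edges are good, as above. For an edge of the first kind, one of $\beta_{1 \eps}$ and $\beta_{2 \eps}$ is $1$, and all other $\beta_{i \eps}$ vanish. Hence $u_\eps \geqslant -o(1)$ and $v_\eps \geqslant 0$. By \eqref{combined} there is $c > 0$ such that
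$$
12 \lambda / \delta \geqslant c \ell'' - o(1) \ell'.
$$
An edge of the first kind has a small point $b_i$ on the side of $b_1$ and a small point $b_j$ on the side of $b_2$. By \eqref{keel}, used first with the pair $\{b_2, b_j\}$ and then with $\{b_1, b_2\}$, the edges with given $i$ and $j$ have total thickness at most $\psi_i \leqslant \ell''$. So $\ell' \leqslant n^2 \ell''$. Since $\Psi \leqslant n (\ell' + \ell'')$, we again get a contradiction with \eqref{contrary}.
\end{proof}

\section{Covers of conic bundles}

In this section we prove Theorem \ref{structure}. Let $X \rightarrow \Pro^1_{\ka}$ be a relatively minimal conic bundle with generic fibre $C$. Let $Y \dashrightarrow X$ be a cover of degree $\delta$ by a geometrically rational surface. Assume that the generic fibre $F$ of $Y \dashrightarrow \Pro^1_{\ka}$ is geometrically irreducible of genus $g \geqslant 2$. We use the notation of Subsection \ref{covers} for $F \rightarrow C$. Semistable reduction does not increase the normalized degree of the Hodge bundle, so Lemma \ref{budget} gives
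\begin{equation}
\label{lambdag}
\lambda \leqslant g.
\end{equation}

Let $v \in \Pro^1(\kka)$ be one of the $d(X)$ points with a degenerate fibre, lying over a closed point~$p$. Let $K_p$ be the completion of $K$ and $\pi$ be a uniformizer. Over $\kka[[\pi]]$ the surface $X$ is given by $xy = \pi$ in $\Pro^1 \times \Pro^1$. On the Berkovich curves of $C$ and $F$ over the completed algebraic closure of $K_p$ consider the function
$$
\rho = \min \{ 1, \max \{ 0, \operatorname{val}(x) \} \}, \qquad \operatorname{val}(\pi) = 1.
$$
On $C$ the sets $\rho = 0$ and $\rho = 1$ are closed discs, joined by a segment of length $1$. The two components of the fibre are conjugate, so some element of $\Gal(\overline{K}_p / K_p)$ transforms $\rho$ into~$1 - \rho$.

The components of the stable reduction of $F$ at $v$ are points of its Berkovich curve. The \textit{weight} of a component is the degree of the dualizing sheaf on it. The weights are positive and their sum is $2g - 2$.

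\begin{definition}
The point $v$ is \textit{balanced} if the components with $\rho = 0$ have total weight at least $(g - 1)/2$. By symmetry the same then holds for $\rho = 1$.
\end{definition}

\begin{lemma}
\label{balanced}
At least $d(X) - 48$ points are balanced.
\end{lemma}

\begin{proof}
The local monodromy $T = T_v$ acts on the stable reduction. Let $m$ be the total weight of the components that it fixes pointwise. If $0 < r = \operatorname{val}(x) < 1$ on a $T$-invariant component, then $T$ multiplies the reduction of $x / \pi^r$ by a nontrivial root of unity. So the pointwise fixed components have $\rho \in \{0, 1\}$. If $v$ is not balanced, we get $m < g - 1$.

The graded pieces of $H^1(F)$ are the first homology and cohomology of the dual graph and the groups $H^1$ of the normalized components $E$. Therefore
$$
2 - \tr(T | H^1(F)) = \sum_{T(E) = E} \chi_{\mathrm{top}}(E^T) - 2 n_+ + 2 n_-,
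$$
where $n_+$ and $n_-$ count the fixed nodes whose branches are preserved and interchanged respectively. The former give $2 n_+$ distinct points of the sets $E^T$. After these points are removed, a pointwise fixed component contributes minus its weight and any other component contributes a nonnegative number. Hence $\tr T \leqslant m + 2$.

The eigenvalues of $T$ are roots of unity. By Lemma \ref{budget}, at a point that is not balanced
$$
e_v \geqslant \tfrac{1}{2} (2g - \tr T) > \tfrac{1}{2} (g - 1).
$$
So there are at most $24g / (g - 1) \leqslant 48$ such points.
\end{proof}

\begin{lemma}
\label{contribution}
Let $d'$ be the number of balanced points. Then both $\Psi$ and $12 \lambda$ are at least $d' (g - 1) / (4 \delta)$.
\end{lemma}

\begin{proof}
Let $v$ be balanced, and let $n_0$ be the number of branch points in each of the discs $\rho = 0$ and $\rho = 1$. The weight of a component is at most the degree of the log canonical class of $\mathcal{F}$ on it, and this class is pulled back from $\mathcal{C}$. The components of the fibre of $\mathcal{C}$ in the disc $\rho = 0$ have total log canonical degree $n_0 - 1$. Hence $\delta (n_0 - 1) \geqslant (g - 1)/2$, and in particular $n_0 \geqslant 2$. So the segment joining the two discs is covered by edges with at least $n_0$ branch points on each side. These edges have $w_\eps \geqslant n_0 / 2$ and total thickness at least $1$. This proves the bound for $\Psi$.

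For the second bound we use Zhang's inequality $\omega^2 \geqslant \sum_v \epsilon_v$ for the square of the relative dualizing sheaf of the stable model (\cite{Zh93}, see also \cite{Zh10} and \cite[Section 2]{Cin11}). Here
$$
\epsilon_v = \int_{\Gamma_v} \sum_E \operatorname{weight}(E) \, r(E, \xi) \, d\mu(\xi),
$$
where $\Gamma_v$ is the metrized dual graph, $r$ is the effective resistance, and $\mu$ is a probability measure (the admissible one).

The function $\rho$ is nonconstant only over the segment, where its slopes are the local degrees of $F \rightarrow C$. These add up to $\delta$ over each point. So the Dirichlet energy of $\rho$ on $\Gamma_v$ is at most $\delta$, and $r(E, \xi) \geqslant (\rho(E) - \rho(\xi))^2 / \delta$. At a balanced point the integrand is thus at least
$$
\frac{g - 1}{2 \delta} \left( \rho(\xi)^2 + (1 - \rho(\xi))^2 \right) \geqslant \frac{g - 1}{4 \delta}.
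$$
Finally, $12 \lambda \geqslant \omega^2$ by Noether's formula.
\end{proof}

\begin{proposition}
\label{genuszero}
There is a constant $c(N) \geqslant 13$ with the following property. Let $X \rightarrow \Pro^1_{\ka}$ be a conic bundle with $d(X) > c(N)$ and generic fibre $C$. Let $Y \dashrightarrow X$ be a primitive cover by a geometrically rational surface, whose monodromy group does not involve $\AG_N$. If the generic fibre $F$ of $Y \dashrightarrow \Pro^1_{\ka}$ is geometrically irreducible, then $F \cong C$.
\end{proposition}

\begin{proof}
Since $d(X) > 0$, the class $\alpha$ of $C$ is nonzero and $C(K) = \varnothing$. Let $g$ be the genus of~$F$.

Suppose that $g \geqslant 2$. If $\delta < \delta_0$ then \eqref{lambdag} and Lemma \ref{contribution} give $d' \leqslant 96 \delta_0$. If $\delta \geqslant \delta_0$ then Proposition \ref{slope} gives
$$
12 g \geqslant 12 \lambda \geqslant c_0 \delta \Psi \geqslant c_0 d' (g - 1) / 4,
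$$
so $d' \leqslant 96 / c_0$. By Lemma \ref{balanced} both cases are excluded if $c(N) = 48 + 96 \max \{ \delta_0, 1 / c_0 \}$.

Suppose that $g = 1$. The class $\alpha$ vanishes over $K(F)$. Hence $F$ does not have good reduction at a ramification point of $\alpha$: otherwise the residue of $\alpha$ would survive in the function field of the special fibre. A relatively minimal genus one fibration on a rational surface has at most one multiple fibre and at most $12$ other singular fibres. So $d(X) \leqslant 13$, a contradiction.

Thus $F$ is a conic whose function field splits $\alpha \ne 0$. By Witt's theorem $F \cong C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Factor $f$ into primitive covers
$$
\Pro^2_{\ka} \approx Y_r \dashrightarrow \ldots \dashrightarrow Y_1 \dashrightarrow Y_0 = X,
$$
where $\approx$ denotes birational equivalence over $\ka$. All $Y_i$ are geometrically rational. Let $K_i$ be the algebraic closure of $\ka(t)$ in $\ka(Y_i)$. By L\"uroth's theorem $K_i$ is a rational function field, so it corresponds to a map $\varphi_i: \Pro^1_{\ka} \rightarrow \Pro^1_{\ka}$. Since $\ka(X)$ is regular over $\ka(t)$, the group $\Mon(\varphi_i)$ is a quotient of $\Mon(f)$.

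Suppose that $d(X_{\varphi_i}) > c(N)$ for all $i$. We show by induction that $Y_i \approx X_{\varphi_i}$ over the base. If $K_{i + 1} \ne K_i$ then $\ka(Y_{i + 1}) = \ka(Y_i) K_{i + 1}$ by primitivity, so $Y_{i + 1}$ is a base change of $Y_i$. If $K_{i + 1} = K_i$ then the generic fibres of $Y_{i + 1}$ and $Y_i$ are isomorphic by Proposition \ref{genuszero}. Therefore $X_{\varphi_r}$ is $\ka$-rational, contrary to Theorem \ref{ratcrit}.
\end{proof}

\section{Examples}

In this section we prove Theorem \ref{main}. Let $\mathcal{O} \subset \ka$ be a discrete valuation ring with uniformizer $s$ and Hilbertian residue field $\ka_0$ of characteristic zero. We identify the completion of $\ka$ with $\ka_0((s))$. Let $N \geqslant 6$ be even.

The polynomial $u^N - u$ has $N - 1$ distinct critical values, so the Galois group of $u^N - u - t$ is $\SG_N$ over any field of constants of characteristic zero. Let $u_1, \ldots, u_N$ be its roots. For a subset $I \subset \{1, \ldots, N\}$ with $N / 2$ elements put $\theta_I = \sum_{i \in I} u_i$. These elements are pairwise distinct, and complementary subsets give opposite elements. Define
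$$
P(t, z) = \prod_{I \ni 1} (\theta_I^2 - z) \in \Q[t, z].
$$

Fix an integer $m > \max \{ c(N), 2^{N + 2} \}$ and an extension $E / \ka_0$ of degree $m$. There is $\xi \in E$ such that $E = \ka_0(\xi)$, the splitting field $\widetilde{E}$ of $u^N - u - \xi$ has Galois group $\SG_N$ over $E$, and the values $\theta_I(\xi) \in \widetilde{E}$ are distinct. Indeed, one can shift any primitive element by a suitable element of $\ka_0$, because a Hilbert subset of $E$ contains a Hilbert subset of $\ka_0$ (see \cite[Chapter 12]{FJ08}). Let $q \in \mathcal{O}[t]$ be a monic lift of the minimal polynomial of $\xi$.

\begin{example}
\label{example}
Put $a(t) = q(t) / s$. Let $X \rightarrow \Pro^1_{\ka}$ be a conic bundle with generic fibre
$$
x^2 - a(t) y^2 = P(t, a(t)) z^2.
$$
Its Brauer class is the symbol $\alpha = (a(t), P(t, a(t)))$.
\end{example}

\begin{lemma}
\label{unirational}
The surface $X$ has a parametrization of degree $N$ with monodromy group~$\SG_N$.
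\end{lemma}

\begin{proof}
The polynomial $\prod_{I \ni 1} (\theta_I - w)$ has coefficients in $\Q(u_1)$. Write it as $A(w^2) + w B(w^2)$. Then $P(t, z) = A(z)^2 - z B(z)^2$. So after the base change $t = u_1^N - u_1$ the conic bundle has the section $(A(a) : B(a) : 1)$ and becomes $\ka$-rational.
\end{proof}

Consider the ring $R = E[[s, t - \xi]]$, which contains $\mathcal{O}[t]$. A primitive polynomial in $\mathcal{O}[t]$ that lies in the maximal ideal of $R$ has a reduction vanishing at $\xi$. Therefore
\begin{equation}
\label{units}
\text{nonzero polynomials in } \ka[t] \text{ of degree less than } m \text{ are invertible in } R[1/s].
\end{equation}

\begin{lemma}
\label{survive}
Let $\varphi: \Pro^1_{\ka} \rightarrow \Pro^1_{\ka}$ be a finite morphism such that $\Mon(\varphi)$ does not involve $\AG_N$. Then $d(X_\varphi) \geqslant m$.
\end{lemma}

\begin{proof}
First we find a ramification point of $\alpha$. By Hensel's lemma all $\theta_I$ lie in $\widetilde{E}[[t - \xi]]$. Fix a subset $I \ni 1$ and put $E_I = E(\theta_I(\xi)^2)$. Then $\theta_I^2 \in E_I[[t - \xi]]$, and the equation $q(t) = s \theta_I(t)^2$ has a simple root $t_I \in \xi + s E_I[[s]]$. At $t = t_I$ the other factors of $P(t, a(t))$ have values $\theta_{I'}(t_I)^2 - \theta_I(t_I)^2$, which are units. So $t_I$ is a simple root of the polynomial $P(t, a(t)) \in \ka[t]$. It defines a closed point $p$, of degree at least $m$ by \eqref{units}. The residue of $\alpha$ at $p$ is the class of $a(t_I) = \theta_I(t_I)^2$. This is a unit of $E_I[[s]]$ with reduction $\theta_I(\xi)^2$.

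Next we describe $\varphi$ over $R$. Factor $\varphi$ into primitive covers. If a factor has degree $\delta$ and $r$ geometric branch points, then the Hurwitz formula and Lemma \ref{mindeg} give
$$
2 \delta - 2 \geqslant r \cdot 2^{-N} \delta / 2.
$$
So $r < 2^{N + 2} < m$. Every closed branch point of $\varphi$ is the image of a closed branch point of a factor, and hence has degree less than $m$. In particular $\varphi$ is unramified over $p$. By \eqref{units} the Galois closure of $\varphi$ is \'etale over $R[1/s]$.

By Abhyankar's lemma and purity of the branch locus, for a suitable $e$ this cover extends to an \'etale cover of $E[[s^{1/e}, t - \xi]]$. Thus $\varphi$ has a section over
$$
E'[[s^{1/e}, t - \xi]][1/s],
$$
where $E' / E$ is a Galois extension whose group is a subgroup of $\Mon(\varphi)$. Substituting $t = t_I$, we get a closed point $p'$ over $p$ whose residue field embeds over $\ka(p)$ in $(E' E_I)((s^{1/e}))$.

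The group $\Gal(\widetilde{E} E' / E')$ is a normal subgroup of $\SG_N$. It is nontrivial, since $\Gal(E' / E)$ does not involve $\AG_N$. So it contains $\AG_N$, and therefore an element interchanging $I$ and its complement. This element fixes $E' E_I$ and changes the sign of $\theta_I(\xi) \ne 0$. Hence $\theta_I(\xi)^2$ is not a square in $E' E_I$, and $a(t_I)$ is not a square in $\ka(p')$. So $\varphi^* \alpha$ is ramified at $p'$, and $d(X_\varphi) \geqslant \deg p' \geqslant m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the surface of Example \ref{example}. Assertion (i) is Lemma~\ref{unirational}. Suppose that $X$ has a parametrization whose monodromy group does not involve $\AG_N$. By Theorem \ref{structure} there is a map $\varphi$ such that $\Mon(\varphi)$ does not involve $\AG_N$ and $d(X_\varphi) \leqslant c(N) < m$. This contradicts Lemma \ref{survive}.
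\end{proof}

\begin{remark}
A group involving $\AG_N$ cannot act faithfully on fewer than $N$ points. So $N$ is the least degree of a parametrization of $X$. For $N = 6$ we get a surface with a parametrization of degree $6$ and with no solvable parametrization of any degree.
\end{remark}

\end{document}
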